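\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Db}{\mathbf{D}^b}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\mf}{mf}
\DeclareMathOperator{\Ku}{Ku}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\wt}{wt}

\begin{document}
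\title[Derived equivalences for Kuznetsov components]
{Derived equivalences for Kuznetsov components of complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth complex Fano complete intersection, of any dimension and any multidegree. We prove that the Kuznetsov component of $X$ is the bounded derived category of a noetherian abelian category. The proof rests on a criterion for a realization functor to be an equivalence, which can be checked one stratum at a time.
\end{abstract}

\maketitle

\section{Introduction}

Let $\cD$ be an algebraic triangulated category and $\cB$ the heart of a bounded $t$-structure on it. The inclusion of $\cB$ extends to a realization functor $\Db(\cB)\rightarrow \cD$; see \cite{BBD}. Chen, Han and Zhou \cite{CHZ} determine when this functor is an equivalence, in the case where $\cD$ is the derived category of an abelian category and $\cB$ is an HRS-tilt \cite{HRS}. Among their motivations are K3 surfaces and stability conditions.

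In those subjects, $\cD$ is often not given as a derived category, and the first question is whether it is one. The basic examples are as follows. Let $X\subseteq \mathbb{P}^{n-1}$ be a smooth complete intersection of degrees $d_1,\dots,d_c\geq 2$ with $r=n-\sum d_j>0$. Its \emph{Kuznetsov component} is defined by the semiorthogonal decomposition
$$\Db({\rm coh}\,X)=\langle \Ku(X), \cO_X,\dots,\cO_X(r-1)\rangle.$$
Our main result answers the question for all of these categories.

\vskip 8pt
\noindent {\bf Theorem A.}\quad \emph{Let $X$ be a smooth complex Fano complete intersection. Then $\Ku(X)$ has a bounded $t$-structure whose heart $\cB$ is noetherian of finite global dimension, and whose realization functor $\Db(\cB)\rightarrow \Ku(X)$ is an equivalence.}
\vskip 8pt

We mention the earlier work. For intersections of quadrics, such a description is provided by sheaves of Clifford algebras \cite{Ku}. Li, Pertusi and Zhao \cite{LPZ} obtain one for cubic fourfolds, and also for Gushel--Mukai varieties and quartic double solids, using hearts constructed by iterated HRS-tilting as in \cite{BLMS}. Kuznetsov, Liu and Perry \cite{KLP} construct a bounded $t$-structure when $r=1$. For hypersurfaces, Aravena, Liu and Tevelev \cite{ALT} construct the Gepner stability conditions conjectured by Toda \cite{To}; see also \cite{Wu}. Their theorem for Fermat hypersurfaces is an input to our proof.

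When the degrees are not all equal, $\Ku(X)$ is not fractional Calabi--Yau \cite{KP}. We then glue the $t$-structure from several pieces, one for each degree. The usual criterion in terms of Yoneda extensions is ill suited to this gluing, since it may fail on the subcategory supported on a closed stratum; see Example~\ref{exm:23}. We use the following criterion instead.

\vskip 8pt
\noindent {\bf Theorem B.}\quad \emph{Let $\cD$ be a pretriangulated dg category over $\C$ with a bounded $t$-structure and heart $\cB$. Assume that $\Hom(\Id,\Sigma^{i}F)=0$ for each $i<0$ and each left $t$-exact endofunctor $F$ of $\Ind\cD$ which preserves coproducts. Then the realization functor $\Db(\cB)\rightarrow\cD$ is an equivalence.}
\vskip 8pt

Our construction uses the equations of $X$. We do not know whether Theorem A holds for arbitrary Fano manifolds.

Section 2 contains the proof of Theorem B (= Theorem~\ref{thm:B}) and some facts on factorizations. In Section 3, we construct $t$-structures for families of weighted homogeneous polynomials. In Section 4, we deduce Theorem A from three propositions; see Theorem~\ref{thm:A}. Section 5 treats Gepner hearts and intersections of a quadric and a cubic.

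\section{Preliminaries}

We work over $\C$. All triangulated categories, functors and natural transformations are taken in the enhanced sense, that is, in $\C$-linear stable $\infty$-categories. The translation functor is $\Sigma$. Functors between compactly generated categories are assumed to preserve coproducts, and $\cT^c$ denotes the subcategory of compact objects of $\cT$.

An object or a functor is \emph{filtered by} some others if it is a finite iterated extension of them. A complex is \emph{coconnective} if it has no cohomology in negative degrees. Coconnective complexes are closed under extensions, limits and filtered colimits.

\subsection{Realization functors}

Let $\cD$ be a small category with a bounded $t$-structure and heart $\cB$, and set $\cT=\Ind\cD$. The $t$-structure extends to $\cT$. Moreover, $\cT^{\leq 0}$, $\cT^{\geq 0}$ and the heart consist of the filtered colimits of objects in $\cD^{\leq 0}$, $\cD^{\geq 0}$ and $\cB$, respectively; see \cite[Section 2]{AGH}.

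We write $\RHom(F,G)$ for the complex of natural transformations between two functors. If $P$ is left adjoint to $Q$, we have
\begin{equation}\label{equ:adj}
\RHom(PF,G)\simeq\RHom(F,QG),\qquad \RHom(FQ,G)\simeq\RHom(F,GP).
\end{equation}
Recall that $\cT$ is \emph{smooth} if $\RHom(\Id,-)$ preserves coproducts. We say that the $t$-structure has \emph{connective diagonal} if $\RHom(\Id,F)$ is coconnective for each left $t$-exact functor $F\colon\cT\rightarrow\cT$.

\begin{thm}\label{thm:B}
If the $t$-structure has connective diagonal, then the realization functor $\Db(\cB)\rightarrow\cD$ is an equivalence.
\end{thm}

\begin{proof}
For $V\in\cD^{\geq 0}$ and $U\in\cD^{\leq 0}$, set $E_{V,U}=\RHom(V,-)\otimes U$. The Yoneda lemma gives $\RHom(E_{V,U},F)\simeq\RHom(U,FV)$. The closure $\cU$ of these functors under colimits and extensions is the aisle of a $t$-structure on the category of endofunctors \cite[Proposition 1.4.4.11]{Lu}. By the formula, its coaisle consists of the left $t$-exact functors. Hence the hypothesis says that $\Id\in\cU$.

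Suppose that $M\in\cT$ satisfies $\Hom(\cD^{\geq 1},M)=0$. Then each $E_{V,U}(M)$ lies in $\cT^{\leq 0}$. Since $\Id\in\cU$, we infer that $M\in\cT^{\leq 0}$.

Now let $Y\in\cB$. Set $M_0=Y$, and let $M_{i+1}$ be the cone of the sum of all morphisms from objects of $\cD^{\geq 1}$ to $M_i$. The colimit $M$ satisfies $\Hom(\cD^{\geq 1},M)=0$, and thus lies in $\cT^{\leq 0}$. The cone $C$ of $Y\rightarrow M$ lies in $\cT^{\geq 0}$ by construction. Therefore $C$ is in the heart, and is a filtered colimit of objects in $\cB$.

Take $f\colon Y'\rightarrow\Sigma^i Y$ with $Y'\in\cB$ and $i\geq 2$. Since $\Hom(Y',\Sigma^iM)=0$, it factors through $\Sigma^{i-1}C$. As $Y'$ is compact, it factors through $\Sigma^{i-1}C_0$ for some $C_0\in\cB$. By induction, $f$ is a composition of morphisms of degree one between objects of $\cB$. So every such $f$ comes from a Yoneda extension, and we apply \cite[Lemma 2.1(3) and Corollary 2.8]{CHZ}.
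\end{proof}

\begin{exm}\label{exm:P}
The standard $t$-structure on $\Db({\rm coh}\,\mathbb{P}^s)$ has connective diagonal. Indeed, Beilinson's resolution shows that $\Id$ is filtered by functors $\Sigma^iE_{V,U}$, where $U$ and $V$ are vector bundles and $i\geq 0$. The same holds for a finite product of such categories, where the $t$-structure on each factor may be shifted.
\end{exm}

\subsection{Factorizations}\label{sec:mf}

Let $A$ be a finitely generated commutative algebra, graded by $\Z$ or $\Z^2$, and let $W\in A$ be homogeneous of degree $h\neq 0$. We allow $W=0$. A \emph{factorization} is a pair of maps $M_1\rightarrow M_0\rightarrow M_1(h)$ of graded modules, both of whose compositions equal $W$.

We denote by $\MF(A,W)$ the coderived category of factorizations. It is equivalent to the homotopy category of factorizations with injective components and, if $A$ is regular, to the one with projective components. It is compactly generated, and $\mf(A,W)=\MF(A,W)^c$ consists of the direct summands of finitely generated factorizations. We have $\Sigma^2=(h)$. For these facts and the following ones, we refer to \cite{BFK,EP}.

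For a homogeneous ideal $\mathfrak a=(z_1,\dots,z_s)$, the pushforward $i_*$ from $A/\mathfrak a$ preserves compact objects, and has the right adjoint $i^!=\Hom_A(A/\mathfrak a,-)$, computed on injective factorizations. For $J\subseteq\{1,\dots,s\}$, set $z_J=\prod_{j\in J}z_j$. Local cohomology gives an exact triangle of functors
\begin{equation}\label{equ:loc}
\Gamma\longrightarrow\Id\longrightarrow\Lambda\longrightarrow\Sigma\Gamma .
\end{equation}
Here $\Gamma$ is the colimit of the functors $\Hom_A(A/\mathfrak a^k,-)$, and also of the functors $\Gamma_k=\Hom_A(A/(z_1^k,\dots,z_s^k),-)$. By the \v{C}ech complex, $\Lambda$ is filtered by shifts of the localizations $(-)[z_J^{-1}]$ with $J\neq\emptyset$.

Assume that the $z_j$ are among the variables of a polynomial ring $A$. Then $i_*$ has a left adjoint $i^*$, which preserves compact objects. The Koszul complex shows that
\begin{equation}\label{equ:shriek}
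i^!\simeq\Sigma^{-s}i^*(\deg z_1\cdots z_s),
\end{equation}
and that both $i_*i^*$ and $i^*i_*$ are filtered by the functors
\begin{equation}\label{equ:kos}
\Sigma^{|J|}(-\deg z_J),\qquad J\subseteq\{1,\dots,s\}.
\end{equation}
The term with $J=\emptyset$ corresponds to the unit and the counit, respectively.

\section{Families of weighted homogeneous polynomials}

Throughout this section, we fix $e\geq 2$. Let $B$ be a polynomial ring with one element inverted, placed in degree zero; the case $B=\C$ is included. A \emph{pair} $(A,W)$ over $B$ consists of a $\Z$-graded ring $A=B[z_1,\dots,z_s]$ with $0<\deg z_j<e$ and an element $W$ of degree $e$.

For a closed point $b$ of ${\rm Spec}\,B$, we denote by $M_b$ the derived specialization of $M\in\MF(A,W)$ at $b$. The \emph{top} of $M$ is its derived restriction $\overline M\in\MF(B,0)$ to $z=0$. A factorization of zero over $B$ is an $e$-tuple of complexes, so $\mf(B,0)\simeq\Db(B)^e$.

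We will consider bounded $t$-structures whose aisle $\cD^{\leq 0}$ satisfies
\begin{equation}\label{equ:star}
\cD^{\leq 0}(a)\subseteq\cD^{\leq 0}\ \mbox{ for } a\geq 0,\qquad
\Sigma\cD^{\leq 0}(-a)\subseteq\cD^{\leq 0}\ \mbox{ for } 0\leq a\leq e/2.
\end{equation}

\subsection{Induced $t$-structures}

\begin{lem}\label{lem:top}
Let $(A,W)$ be a pair and $M\in\MF(A,W)$.
\begin{enumerate}
\item If $M$ is compact and $\overline M=0$, then $M=0$.
\item If $\overline M$ is compact, then there is a morphism from $M$ to a compact object which induces an isomorphism of tops.
\end{enumerate}
\end{lem}

\begin{proof}
For a compact object $N$, we have $\Hom(N,N(-a))=0$ for $a\gg 0$. So $N=0$ as soon as the cone of some $z_j$ on $N$ vanishes. The iterated cone of $z_1,\dots,z_s$ on $M$ is the pushforward of $\overline M$. This proves (1).

For (2), we may assume that $M$ has free components, so that its underlying module is $A\otimes_B\overline M$. Since $B$ is regular, $\overline M$ is homotopy equivalent to a finitely generated projective factorization $V$. Contractible projective factorizations over $B$ lift to contractible ones over $A$. After adding such a summand to $M$, we have $\overline M=V\oplus C^+\oplus C^-$, where the differential preserves $V$ and maps $C^+$ isomorphically onto $C^-$.

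Let $\widehat M$ be the degreewise $(z)$-adic completion of $M$, with differential $d$. Then $\widehat M=(A\otimes_BV)\oplus\widehat C^+\oplus\widehat C^-$, where $\widehat C^{\pm}$ is the completion of $A\otimes_BC^{\pm}$. The component $\widehat C^+\rightarrow\widehat C^-$ of $d$ is invertible, since it is so modulo $(z)$. Hence $\widehat C^+\oplus d\widehat C^+$ is a subfactorization, and the quotient has underlying module $A\otimes_BV$. The map from $M$ to this quotient is the required one.
\end{proof}

The next lemma adapts Polishchuk's method of inducing $t$-structures \cite[Section 2]{Po}. Its use for ramified covers, under hypotheses like \eqref{equ:star}, follows Li \cite{Li}. Some care is needed because the functors may kill non-compact objects.

\begin{lem}\label{lem:induce}
Let $(A,W)$ and $(A',W')$ be pairs over $B$. Assume that $\mf(A',W')$ has a bounded $t$-structure satisfying \eqref{equ:star}. Let $F\colon\MF(A,W)\rightarrow\MF(A',W')$ be one of the following functors.
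\begin{enumerate}
\item[(a)] The pushforward, where $(A,W)$ is obtained from $(A',W')$ by setting to zero some variables of degrees at most $e/2$.
\item[(b)] The pullback along $A=B[z]\rightarrow A'=B[u]$, $z_j\mapsto u_j^{w_j}$, where $w_j=\deg z_j$, $\deg u_j=1$ and $W'=W$. Here we assume that the $t$-structure is invariant under the group $\prod\mu_{w_j}$.
\item[(c)] The restriction, where $(A',W')$ is obtained from $(A,W)$ by setting to zero some variables of degrees greater than $e/2$.
\end{enumerate}
Then $F$ is conservative on $\mf(A,W)$. The preimages of the aisle and the coaisle form a bounded $t$-structure on $\mf(A,W)$, which satisfies \eqref{equ:star}.
\end{lem}

\begin{proof}
In (b) and (c), we have $\overline{FM}=\overline M$. In (a), write $A'=A[y]$ and $W'=W+\sum y_kg_k$. Then $FM$ is the tensor product of $M\otimes_AA'$ with the Koszul factorization of $\sum y_kg_k$. As the $y_k$ and $g_k$ have positive degrees, we obtain
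\begin{equation}\label{equ:top}
\overline{FM}\simeq\bigoplus\nolimits_J\Sigma^{|J|}\overline M(-\deg y_J).
\end{equation}
Thus in all cases $\overline M$ is a summand of $\overline{FM}$. By Lemma~\ref{lem:top}(1), $F$ is conservative on compact objects.

The functor $F$ has a left adjoint $G$, and both preserve compact objects. We claim that $FG$ is right $t$-exact. In (a), this follows from \eqref{equ:kos} and \eqref{equ:star}. In (c), by \eqref{equ:shriek} and \eqref{equ:kos}, the functor $FG$ is filtered by compositions of functors $\Sigma^{-1}(w)=\Sigma(w-e)$ with $0<e-w<e/2$, and \eqref{equ:star} applies again. In (b), $G$ is the restriction of scalars twisted by $\delta=\sum(w_j-1)$. The identity $u^w-v^w=\prod_{\eta^w=1}(u-\eta v)$ filters $A'\otimes_AA'$ by the graphs of the elements $g$ of the group, with twists between $-\delta$ and $0$. So $FG$ is filtered by functors $g^*(a)$ with $a\geq 0$. This proves the claim.

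Let $U$ be the preimage in $\mf(A,W)$ of the given aisle, and let $\cU$ be the aisle that it generates in $\MF(A,W)$. For the resulting $t$-structure, $F$ is right $t$-exact. By the claim so is $G$, and hence $F$ is $t$-exact.

For compact $M$, we have $M(a)\in U$ for $a\gg 0$, because $(e)=\Sigma^2$. So all shifts of $M[z_j^{-1}]$ lie in $\cU$. The objects $M$ with this property form a localizing subcategory, so every object has it. If $\overline K=0$, then $\Gamma K=0$ for the ideal $(z)$. We infer from \eqref{equ:loc} that $K\in\cU$.

Let $M$ be compact and set $N=\tau^{\geq 1}M$. Then $FN=\tau^{\geq 1}FM$ is compact, and so is $\overline N$. Lemma~\ref{lem:top}(2) gives an exact triangle $K\rightarrow N\rightarrow N'\rightarrow\Sigma K$ with $N'$ compact and $\overline K=0$. Its first morphism vanishes, since $K\in\cU$. Thus $N$ is a summand of $N'$, and the $t$-structure restricts to $\mf(A,W)$. The remaining statements hold because $F$ is $t$-exact, conservative on compact objects, and commutes with twists.
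\end{proof}

\subsection{Fermat polynomials}

We fix a large integer $m$, and set $W_0=y_1^e+\cdots+y_m^e$ with $\deg y_k=1$. Let $\zeta=\exp(2\pi\sqrt{-1}/e)$. We will use Toda's conjecture \cite{To} for $W_0$.

\begin{thm}[\cite{ALT}]\label{thm:ALT}
There is a stability condition $(Z_0,\cP_0)$ on $\mf(\C[y],W_0)$, with the support property for a lattice of finite rank, such that $\cP_0(\phi)(1)=\cP_0(\phi+2/e)$. Its central charge is Toda's. In particular, $Z_0(M)$ lies in $\Z[\zeta]$, depends only on $\overline M$, and satisfies $Z_0(M(1))=\zeta Z_0(M)$.
\end{thm}

We perturb this stability condition to make its heart noetherian. Choose an additive map $\ell\colon\Z[\zeta]\rightarrow\mathbb{Q}[\sqrt{-1}]$ close to the inclusion into $\C$. By Bridgeland's deformation theorem \cite{Bri}, there is a stability condition $(Z,\cP)$ with $Z=\ell Z_0$ and $d(\cP,\cP_0)<1/(2e)$. Then
\begin{equation}\label{equ:drift}
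\cP(\phi)(a)\subseteq\cP\Bigl(\phi+\frac{2a-1}{e},\ \phi+\frac{2a+1}{e}\Bigr).
\end{equation}
Recall from \cite[Lemma 6.4]{Bri} that two slicings at distance less than one, which are compatible with the same central charge, coincide. If $e$ is even, then $\Sigma(-e/2)$ fixes $\cP_0$ and $Z$, and therefore fixes $\cP$. Together with \eqref{equ:drift}, this shows that every aisle $\cP(>\phi)$ satisfies \eqref{equ:star}.

We endow $\mf(\C[y],W_0)$ with the aisle $\cP(>0)$. Its heart $\cN$ is noetherian, since $Z$ has discrete image \cite[Proposition 5.0.1]{AP}. The following is a version of the constant families of \cite{AP,Po}.

\begin{lem}\label{lem:const}
The category $\mf(B[y],W_0)$ has a bounded $t$-structure with noetherian heart, which satisfies \eqref{equ:star}. Inverting an element of $B$ is $t$-exact. An object $M$ lies in the aisle if and only if $M_b\in\cP(>0)$ for all closed points $b$.
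\end{lem}

\begin{proof}
We identify $\MF(B[y],W_0)$ with the category of $B$-modules in $\MF(\C[y],W_0)$. It has a $t$-structure for which the forgetful functor is $t$-exact. Its aisle satisfies \eqref{equ:star}, and localization is $t$-exact. The heart consists of the $B$-modules in $\Ind\cN$. Call such a module finitely generated if it is a quotient of $B\otimes N$ with $N\in\cN$. By the usual proof of Hilbert's basis theorem, these modules are noetherian. It follows that compact objects are bounded with finitely generated cohomology.

We show that each finitely generated $H$ is compact. By induction and localization, it suffices to treat $B=\C[t]$, with $\cN$ an arbitrary noetherian heart. Let $H_0\in\cN$ be a subobject generating $H$, and set $H_k=\sum_{i\leq k}t^iH_0$. The epimorphisms $t\colon H_k/H_{k-1}\rightarrow H_{k+1}/H_k$ are invertible for all large $k$. For such $k$, the sequence
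$$0\longrightarrow B\otimes H_{k-1}\xrightarrow{\,t\otimes 1-1\otimes t\,}B\otimes H_k\longrightarrow H\longrightarrow 0$$
is exact, so $H$ is compact. Hence the $t$-structure restricts to compact objects.

Specialization is right $t$-exact. Conversely, let $H=H^i(M)$ be the highest nonzero cohomology of a compact object, and let $H'$ be a simple quotient of $H$. The division ring ${\rm End}(H')$ is a finitely generated $B$-module, because $H'$ is compact. So $H'$ is annihilated by a maximal ideal $\mathfrak m_b$. Then $H^i(M_b)=H/\mathfrak m_bH\neq 0$.
\end{proof}

As in \cite{ALT}, we pass to other polynomials by taking linear sections. Let $(B[u],W)$ be a pair whose variables have degree one. A \emph{presentation} is a graded homomorphism $B[y]\rightarrow B[u]$ of $B$-algebras sending $W_0$ to $W$ which, after a $B$-linear change of the $y_k$, just sets some variables to zero.

A presentation exists for all large $m$. Indeed, $W$ is a sum of products of $e$ linear forms. By polarization, it is a sum of $e$-th powers of linear forms. We append the forms $u_j$ and $\eta u_j$ with $\eta^e=-1$, and then some zeros.

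By Lemmas~\ref{lem:const} and~\ref{lem:induce}(a), a presentation induces a $t$-structure on $\mf(B[u],W)$. The induction in the next proof is modelled on the uniqueness argument of \cite{LMPSZ}; compare the uniqueness theorem in \cite{ALT}.

\begin{lem}\label{lem:indep}
For $B=\C$, this $t$-structure does not depend on the presentation.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:induce}(a) to all the aisles $\cP(>\phi)$. We obtain a slicing on $\mf(\C[u],W)$, in which an object is semistable of phase $\phi$ if and only if its pushforward is. By \eqref{equ:top}, the induced central charge is independent of the presentation.

Let $\cP_1$ and $\cP_2$ be the slicings given by two presentations. We prove that they agree by induction on the number of variables. If there are none, the presentation is unique. Otherwise, take a variable $u$ and a nonzero $M\in\cP_1(\phi)$, and form the exact triangle
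$$M(-1)\stackrel{u}\longrightarrow M\longrightarrow C\longrightarrow\Sigma M(-1).$$
By \eqref{equ:star} and \eqref{equ:drift}, the $\cP_1$-phases of $C$ lie in $[\phi,\phi+1-1/e]$. Since $C$ is pushed forward from the hyperplane $u=0$, its $\cP_2$-phases are the same by induction.

Denote by $\phi^{+}$ and $\phi^-$ the largest and the smallest $\cP_2$-phase. By \eqref{equ:drift}, we have $\phi^{\pm}(M(-1))\leq\phi^{\pm}(M)-1/e$. The triangle then forces $\phi^+(M)\leq\phi^+(C)$ and $\phi^-(M(-1))\geq\phi^-(C)-1$. So the $\cP_2$-phases of $M$ differ from $\phi$ by at most $1-1/e$. We conclude by \cite[Lemmas 6.1 and 6.4]{Bri}.
\end{proof}

\subsection{Arbitrary weights}

Let $(A,W)$ be a pair over $B$. We call a variable \emph{light} if its degree is at most $e/2$, and \emph{heavy} otherwise. Setting the heavy variables to zero gives a pair $(A^\flat,W^\flat)$. Extracting roots of the light variables as in Lemma~\ref{lem:induce}(b) then gives a pair $(A^\sharp,W^\sharp)$, all of whose variables have degree one.

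We call $(A,W)$ \emph{admissible} if $(A^\sharp,W^\sharp)$ has a presentation and $W$ lies in the ideal generated by the variables of degree one. Admissibility passes to localizations and specializations of $B$.

\begin{prop}\label{prop:family}
For each admissible pair, $\mf(A,W)$ has a bounded $t$-structure, such that the following statements hold.
\begin{enumerate}
\item The heart is noetherian, and the aisle satisfies \eqref{equ:star}.
\item Inverting an element of $B$ is $t$-exact. An object $M$ lies in the aisle if and only if all the $M_b$ do.
\item For $B=\C$, an isomorphism of pairs which rescales the variables is $t$-exact.
\item The restriction to $(A^\flat,W^\flat)$ is $t$-exact and conservative. The pushforward $\mf(B,0)=\Db(B)^e\rightarrow\mf(A^\flat,W^\flat)$ is $t$-exact, if each factor carries a suitable shift of its standard $t$-structure. These shifts depend only on the degrees of the variables.
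\end{enumerate}
\end{prop}

\begin{proof}
A presentation induces a $t$-structure on $\mf(A^\sharp,W^\sharp)$. By Lemma~\ref{lem:const}, its aisle is detected at the closed points. By Lemma~\ref{lem:indep}, it is therefore independent of the presentation, and is preserved by linear isomorphisms of pairs. So we may apply Lemma~\ref{lem:induce}(b), and then Lemma~\ref{lem:induce}(c). This defines the $t$-structures for $A^\flat$ and $A$.

The composite functor to $\mf(B[y],W_0)$ is $t$-exact and conservative, and commutes with localization and specialization. Thus (1) and (2) follow from Lemma~\ref{lem:const}. A rescaling of the variables lifts to $A^\sharp$, which gives (3).

The first statement of (4) holds by construction. By Lemma~\ref{lem:induce}(a), there is a bounded $t$-structure on $\mf(B,0)$ for which the pushforward is $t$-exact. Its aisle is detected at the closed points, just as the standard aisle of $\Db(B)$ is. Moreover, any bounded $t$-structure on $\Db(\C)^e$ is a shift of the standard one on each factor. So it suffices to show that, for $B=\C$, the aisle does not depend on $W$.

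An object $N\in\mf(\C,0)$ is sent to $N\otimes A^\sharp/A^\flat_{>0}A^\sharp$. This is pushed forward from the linear subspace of ${\rm Spec}\,A^\sharp$ on which the degree one variables of $A^\flat$ vanish. On that subspace $W^\sharp$ is zero. By Lemma~\ref{lem:indep}, the $t$-structure there is independent of $W$.
\end{proof}

\section{Complete intersections}

Let $S=\C[x_1,\dots,x_n]$ with $\deg x_i=1$, and let $f_1,\dots,f_c$ be a regular sequence of forms of degrees $d_j\geq 2$, with $1\leq c<n$. Set $R=S/(f_1,\dots,f_c)$, and assume that $X={\rm Proj}\,R$ is smooth. The \emph{graded singularity category} $\mathbf{D}_{\rm sg}(R)$ is the quotient of $\Db({\rm gr}\,R)$ by the perfect complexes.

We recall Orlov's theorem \cite{Or}. If $n>\sum d_j$, then $\mathbf{D}_{\rm sg}(R)\simeq\Ku(X)$. Otherwise, $\mathbf{D}_{\rm sg}(R)$ has a semiorthogonal decomposition into $\Db({\rm coh}\,X)$ and finitely many exceptional objects. In both cases it is proper and idempotent complete, and it is smooth by \cite[Theorem 3.24]{LS}.

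\subsection{The stratification}

Set $A=S[p_1,\dots,p_c]$ and $W=\sum p_jf_j$. We grade $A$ by
$$\deg x_i=(1,0),\qquad \deg p_j=(-d_j,1),\qquad \deg W=(0,1).$$
The functor $N\mapsto N\otimes\C[p]$ is an equivalence $\Db({\rm gr}\,R)\simeq\mf(A,W)$; see \cite{Is,Sh}, and \cite[Section 4]{Hi} for the equivariant form. It sends $R$ to the Koszul factorization of $W$, which up to a shift and a twist also represents $A/(p_1,\dots,p_c)$. So the perfect complexes correspond to the objects supported on $p=0$.

Let $e$ be one of the degrees $d_j$. Denote by $\cT_e$ the quotient of $\MF(A,W)$ by the objects supported on the zero locus of the $p_j$ with $d_j\geq e$. For the smallest $e$, we have $\cT_e^c\simeq\mathbf{D}_{\rm sg}(R)$.

Set $A_e=A/(p_j\mid d_j>e)$ and $I=\{j\mid d_j=e\}$. Denote by $\cZ_e$ the quotient of $\MF(A_e,W)$ by the objects supported on the zero locus of the $p_l$ with $l\in I$. This is the closed stratum of $\cT_e$. For the largest $e$, we have $\cZ_e=\cT_e$.

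We define the \emph{weight} of $g=(a,b)\in\Z^2$ to be $\wt(g)=a+eb$. So $x_i$ has weight one, $p_j$ has weight $e-d_j$, and $W$ has weight $e$. For $l\in I$, the element $\deg p_l$ generates the kernel of $\wt$. Hence $\Z^2$-graded modules over $A_e[p_l^{-1}]$ are the same as $\Z$-graded modules over $A_e/(p_l-1)$. The latter ring, together with $W$, is a pair over $B=\C[p_j\mid j\in I,\ j\neq l]$. We call these pairs the \emph{charts}, and take $m$ so large that all of them are admissible.

\begin{prop}\label{prop:stratum}
The $t$-structures of Proposition~\ref{prop:family} on the charts glue to a bounded $t$-structure on $\cZ_e^c$ with noetherian heart. If $\wt(g)\geq 0$, then $(g)$ is right $t$-exact and $(-g)$ is left $t$-exact. For compact $M$ and $\wt(g)\gg 0$, we have $M(g)\in\cZ_e^{\leq 0}$ and $M(-g)\in\cZ_e^{\geq 1}$.
\end{prop}

\begin{proof}
By Zariski descent, $\cZ_e$ is the limit of the categories $\MF(A_e[p_J^{-1}],W)$ over the nonempty subsets $J\subseteq I$. The same holds for the compact objects, since the cover is finite. Each $l\in J$ gives a $t$-structure on $\mf(A_e[p_J^{-1}],W)$. We claim that it is independent of $l$.

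By Proposition~\ref{prop:family}(2), the aisle is detected by the specializations $(p_j)_{j\in I}=\beta$ with $\beta_l=1$. Changing $l$ replaces $\beta$ by a multiple $\lambda^{-e}\beta$. The two specializations of a graded factorization are identified by the rescaling $x_i\mapsto\lambda x_i$, $p_j\mapsto\lambda^{-d_j}p_j$. So the claim follows from Proposition~\ref{prop:family}(3).

The transition functors are thus $t$-exact, and the limit inherits a $t$-structure. The other statements are checked on the charts, using Proposition~\ref{prop:family}(1) and $(e)=\Sigma^2$.
\end{proof}

\begin{prop}\label{prop:diag}
The $t$-structure on $\cZ_e^c$ has connective diagonal.
\end{prop}

\begin{proof}
The heavy variables are the $p_j$ with $j$ in $H=\{j\mid 2d_j<e\}$. We first trade them for equations. Set $A^\flat=A_e/(p_j\mid j\in H)$ and $Q=A^\flat/(f_j\mid j\in H)$. The $f_j$ with $j\in H$ form a regular sequence. The homogeneous element $W$ is a non-zero-divisor on $Q$, so it defines a flat function. By Hirano's derived Kn\"orrer periodicity \cite[Theorem 4.2]{Hi}, the functor
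$$K\colon\MF(Q,W)\longrightarrow\MF(A_e,W),\qquad N\mapsto N\otimes\C[p_j\mid j\in H]$$
is an equivalence on compact objects, and hence an equivalence. Its composition with the restriction to $A^\flat$ is the pushforward from $Q$ to $A^\flat$.

Let $\mathfrak n\subseteq Q$ be the ideal generated by the $x_i$ and the $p_j$ with $e/2\leq d_j<e$. Then $Q/\mathfrak n=\C[p_l\mid l\in I]$. Let $\cF$ be the quotient of $\MF(Q/\mathfrak n,0)$ by the objects supported at the origin. We have $\cF^c\simeq\Db({\rm coh}\,\mathbb{P}^{|I|-1})^e$, where the sheaf $\cO(k)$ in the $a$-th factor is the twist of $Q/\mathfrak n$ by $(a,0)+k\deg p_l$.

The pushforward along $Q\rightarrow Q/\mathfrak n$, followed by $K$, induces a functor $\kappa_*\colon\cF\rightarrow\cZ_e$ with a right adjoint $\kappa^!$. By Proposition~\ref{prop:family}(4), the functor $\kappa_*$ is $t$-exact for a $t$-structure on $\cF^c$ as in Example~\ref{exm:P}. Hence $\kappa^!$ is left $t$-exact.

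The triangle \eqref{equ:loc} for the ideal $\mathfrak n$ commutes with inverting the $p_l$, so it gives a triangle of endofunctors of $\cZ_e$. Let $F$ be left $t$-exact. We treat $\RHom(\Lambda,F)$ and $\RHom(\Gamma,F)$ separately.

Let $M$ and $M'$ be compact. If $z$ has positive weight, then all shifts of $M[z^{-1}]$ lie in $\cZ_e^{\leq 0}$ by Proposition~\ref{prop:stratum}. Since $FM'$ is bounded below, we have $\RHom(\Lambda M,FM')=0$. The complex $\RHom(\Lambda,F)$ is a limit of products of shifts of these complexes, and so it vanishes.

Each $\mathfrak n^k/\mathfrak n^{k+1}$ is a free $Q/\mathfrak n$-module on finitely many generators of non-negative weights. Therefore $\Gamma$ is a sequential colimit of functors, each filtered by functors $(g)\kappa_*\kappa^!$ with $\wt(g)\geq 0$. By \eqref{equ:adj}, we have
$$\RHom\bigl((g)\kappa_*\kappa^!,F\bigr)\simeq\RHom\bigl(\Id_{\cF},\ \kappa^!(-g)F\kappa_*\bigr).$$
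The last functor is a composition of left $t$-exact ones, so this complex is coconnective by Example~\ref{exm:P}. Passing to extensions and to the limit, we infer that $\RHom(\Gamma,F)$ is coconnective. Then so is $\RHom(\Id,F)$.
\end{proof}

\subsection{Gluing}

Assume that $e$ is not the largest degree, and let $e'$ be the next one. We apply Subsection~\ref{sec:mf} to the ideal $\mathfrak p=(p_j\mid d_j>e)$. This gives $i_*\colon\cZ_e\rightarrow\cT_e$ with its adjoints $i^*$ and $i^!$, and the endofunctors $\Gamma_k$, $\Gamma$ and $\Lambda$ of $\cT_e$. We have $\Lambda=j_*j^*$, where $j^*\colon\cT_e\rightarrow\cT_{e'}$ is the quotient functor and $j_*$ is its right adjoint.

The essential point is that the generators of $\mathfrak p$ have \emph{negative} weights. The construction of the $t$-structure below follows the pattern of perverse coherent sheaves \cite{AB} and staggered sheaves \cite{Ac}.

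\begin{prop}\label{prop:glue}
Assume that $\cT_{e'}^c$ has a bounded $t$-structure with noetherian heart and connective diagonal. Then so does $\cD=\cT_e^c$, with
\begin{align*}
\cD^{\leq 0}&=\{M\in\cD\mid j^*M\in\cT_{e'}^{\leq 0},\ i^*M\in\cZ_e^{\leq 0}\},\\
\cD^{\geq 0}&=\{M\in\cD\mid j^*M\in\cT_{e'}^{\geq 0},\ i^!M\in\cZ_e^{\geq 0}\}.
\end{align*}
\end{prop}

\begin{proof}
\emph{Step 1. The kernel of $j^*$.} Denote by $\cD_0\subseteq\cD$ this kernel, and by $\mathcal H$ the heart of $\cZ_e^c$. The functor $\Gamma_k$ is filtered by functors $i_*(g)i^!$ with $\wt(g)\leq 0$. Any $M\in\cD_0$ is a summand of some $\Gamma_kM$. So $i_*\mathcal H$ generates $\cD_0$ as a thick subcategory.

By \eqref{equ:shriek} and \eqref{equ:kos}, we have $i_*\mathcal H\subseteq\cD^{\leq 0}\cap\cD^{\geq 0}$. Moreover, for $N\in\mathcal H$ the cocone of $i^*i_*N\rightarrow N$ lies in $\cZ_e^{\leq -1}$. So $i_*$ is fully faithful on $\mathcal H$, and its image has no negative extensions. As $i_*$ sends short exact sequences to exact triangles, this image is an admissible abelian subcategory.

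By \cite[1.3.11--1.3.14]{BBD}, the extension closure $\cB_0$ of $i_*\mathcal H$ is the heart of a bounded $t$-structure on the triangulated subcategory that it generates. A category with a bounded $t$-structure is idempotent complete and has $K_{-1}=0$; see \cite{AGH}. Hence this subcategory is $\cD_0$, and $j^*$ is surjective on $K_0$. By \cite{Th}, we conclude that $\cT_{e'}^c$ is the Verdier quotient $\cD/\cD_0$.

\emph{Step 2. The $t$-structure.} Let $M\in\cD^{\leq 0}$ and $N\in\cD^{\geq 1}$. By adjunction, we have $\Hom(M,\Lambda N)=0$, and $\Hom(M,i_*(i^!N(g)))=0$ for $\wt(g)\leq 0$. Since $M$ is compact, it follows that $\Hom(M,\Gamma N)=0$. Thus $\Hom(M,N)=0$.

Now let $M\in\cD$ be arbitrary. By Step 1, the morphism $\tau^{\leq 0}j^*M\rightarrow j^*M$ lifts to a morphism $M_1\rightarrow M$ in $\cD$. Consider the cocone of
$$M_1\longrightarrow M_1\otimes^{\mathbf L}_A A/(p_j^k\mid d_j>e).$$
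It has the same image under $j^*$ as $M_1$, and is filtered by the objects $\Sigma^{|J|-1}M_1(-k\deg p_J)$ with $J\neq\emptyset$. By Proposition~\ref{prop:stratum}, it lies in $\cD^{\leq 0}$ for $k\gg 0$. So we may assume that $M_1\in\cD^{\leq 0}$.

Let $M_2$ be the cone of $M_1\rightarrow M$, and $M_3$ the cone of $\Gamma_kM_2\rightarrow M_2$. Then $j^*M_3=\tau^{\geq 1}j^*M$, and $M_3$ is filtered by the objects $\Sigma^{1-|J|}M_2(k\deg p_J)$ with $J\neq\emptyset$. So $M_3\in\cD^{\geq 1}$ for $k\gg 0$. Finally, we truncate $\Gamma_kM_2$ in $\cD_0$. Then $M$ is an iterated extension of
$$M_1,\qquad\tau^{\leq 0}\Gamma_kM_2,\qquad\tau^{\geq 1}\Gamma_kM_2,\qquad M_3$$
in this order. The first two objects lie in $\cD^{\leq 0}$, and the last two in $\cD^{\geq 1}$. Hence we have a $t$-structure. It is bounded, and both $i_*$ and $j^*$ are $t$-exact.

\emph{Step 3. The heart $\cB$ is noetherian.} The subcategory $\cB_0$ is the kernel of the exact functor $j^*$ on $\cB$. Its objects are filtered by objects of $i_*\mathcal H$. Since $i_*$ is exact and fully faithful on $\mathcal H$, induction on the length of such a filtration shows that $i_*\mathcal H$ is closed under subobjects. So $\cB_0$ is noetherian.

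Let $M\in\cB$. As in Step 2, for $k\gg 0$ the functor $i^!$ sends the cone of $\Gamma_kM\rightarrow M$ into $\cZ_e^{\geq 1}$. Then each morphism from $\cB_0$ to $M$ lifts to $\Gamma_kM$. So the image of $H^0(\Gamma_kM)$ is the largest subobject of $M$ in $\cB_0$.

An ascending chain of subobjects in $\cB$ becomes stationary after applying $j^*$. Dividing by a sufficiently late term, we obtain a chain of subobjects belonging to $\cB_0$. It is contained in the largest one, and so it stabilizes.

\emph{Step 4. The diagonal.} For an endofunctor $G$ of $\cT_{e'}$, the isomorphisms \eqref{equ:adj} give
\begin{equation}\label{equ:open}
\RHom(\Id,j_*Gj^*)\simeq\RHom(j^*j_*,G)=\RHom(\Id,G).
\end{equation}
In particular, smoothness passes from $\cT_e$ to $\cT_{e'}$. It holds for the smallest degree, and thus for all degrees.

Let $F$ be a left $t$-exact endofunctor of $\cT_e$. It is filtered by $\Lambda F\Lambda$, $\Gamma F\Lambda$, $\Lambda F\Gamma$ and $\Gamma F\Gamma$. The complex $\RHom(\Id,\Lambda F\Lambda)$ is coconnective by \eqref{equ:open}, since $j^*Fj_*$ is left $t$-exact.

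We claim that the two mixed terms contribute nothing. It suffices to treat $G=\Gamma F\Lambda_q$ and $G=\Lambda_qF\Gamma$, where $q=p_J$ with $J\neq\emptyset$ and $\Lambda_q=(-)[q^{-1}]$. Let $T$ be the twist by $\deg q$, and regard $q$ as a natural transformation $\Id\rightarrow T$. For $\xi\colon\Id\rightarrow\Sigma^aG$, consider the two composites
$$(q^kG)\circ\xi=(T^k\xi)\circ q^k\qquad\mbox{and}\qquad (Gq^k)\circ\xi=(\xi T^k)\circ q^k.$$
Conjugation by $T^k$ carries the first to the second, because $T$ commutes with $q$. So one vanishes if and only if the other does.

If $G=\Gamma F\Lambda_q$, the colimit of the functors $T^kG$ is $\Lambda_qG=0$. By smoothness, the first composite vanishes for some $k$. Since $Gq^k$ is invertible, we obtain $\xi=0$. If $G=\Lambda_qF\Gamma$, we argue symmetrically, using that $G\Lambda_q=0$ and that $q^kG$ is invertible. This proves the claim.

By smoothness, $\RHom(\Id,\Gamma F\Gamma)$ is the colimit of the complexes $\RHom(\Id,\Gamma_kF\Gamma_k)$. The functor $\Gamma_kF\Gamma_k$ is filtered by functors $i_*(g)i^!Fi_*(g')i^!$, where $g$ and $g'$ have non-positive weights. By \eqref{equ:shriek}, each of these has the form $i_*Gi^*$ for a left $t$-exact endofunctor $G$ of $\cZ_e$. By \eqref{equ:adj}, we have
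$$\RHom(\Id,i_*Gi^*)\simeq\RHom(i^*i_*,G).$$
By \eqref{equ:kos}, this complex is filtered by the complexes $\RHom(\Id,\Sigma^{-|J|}G\circ(\deg p_J))$. Since $\wt(\deg p_J)\leq 0$, they are coconnective by Proposition~\ref{prop:diag}. Therefore $\RHom(\Id,F)$ is coconnective.
\end{proof}

We now obtain Theorem A, in a form which does not require $X$ to be Fano.

\begin{thm}\label{thm:A}
The category $\mathbf{D}_{\rm sg}(R)$ has a bounded $t$-structure whose heart $\cB$ is noetherian of finite global dimension, and whose realization functor $\Db(\cB)\rightarrow\mathbf{D}_{\rm sg}(R)$ is an equivalence. If $X$ is Fano, we have $\Db(\cB)\simeq\Ku(X)$.
\end{thm}

\begin{proof}
For the largest degree $e$, Propositions~\ref{prop:stratum} and~\ref{prop:diag} give a bounded $t$-structure on $\cT_e^c$ with noetherian heart and connective diagonal. By Proposition~\ref{prop:glue} and descending induction, the same holds for the smallest degree, that is, for $\mathbf{D}_{\rm sg}(R)$. Theorem~\ref{thm:B} gives the equivalence.

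It remains to bound the global dimension. The category is smooth and proper, so it has a generator $G$ and a Serre functor $\mathbb{S}$. The objects $G$, $\mathbb{S}G$ and $\mathbb{S}^{-1}G$ are bounded. By Serre duality, the cohomology of $\RHom(G,M)$ and of $\RHom(M,G)$ lies in a finite range independent of $M\in\cB$. By smoothness, $\Id$ lies in the thick subcategory generated by $\RHom(G,-)\otimes G$. Hence the cohomology of $\RHom(M,N)$ lies in a finite range independent of $M,N\in\cB$.
\end{proof}

\section{Examples}

For hypersurfaces, the argument applies to many other hearts, which need not be noetherian.

\begin{cor}\label{cor:gepner}
Let $f\in S$ be a form of degree $e\geq 2$. For any bounded $t$-structure on $\mf(S,f)$ satisfying \eqref{equ:star}, the realization functor is an equivalence. This applies to all the hearts $\cP(\phi,\phi+1]$ of a stability condition with $\cP(\phi)(1)=\cP(\phi+2/e)$.
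\end{cor}

\begin{proof}
By Lemma~\ref{lem:induce}(a), the pushforward from $\mf(\C,0)=\Db(\C)^e$ is $t$-exact for some bounded $t$-structure. The proof of Proposition~\ref{prop:diag}, with $Q=S$ and $\mathfrak n=(x_1,\dots,x_n)$, then shows that the diagonal is connective. We apply Theorem~\ref{thm:B}.
\end{proof}

For $\phi<\psi<\phi+1$, the heart $\cP(\psi,\psi+1]$ is an HRS-tilt of $\cP(\phi,\phi+1]$. So the Gepner stability conditions of \cite{ALT} give a one-parameter family of HRS-tilts, all of which satisfy the equivalent conditions of \cite[Theorem A]{CHZ}.

The last example shows why we do not glue the derived equivalences themselves.

\begin{exm}\label{exm:23}
Let $X$ be the intersection of a smooth quadric $f_1=0$ and a cubic $f_2=0$, with $n\geq 7$ odd. For $e=2$, the category $\cZ_e^c=\mf(S,f_1)$ is equivalent to $\Db(\C)$. Let $E$ be the simple object of its heart; we have $E(1)\simeq\Sigma E$. The variable $p_2$ has weight $-1$. By \eqref{equ:kos}, the object $i^*i_*E$ is filtered by $E$ and $\Sigma^2E$. Therefore
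$$\RHom(i_*E,i_*E)\simeq\C\oplus\Sigma^{-2}\C.$$
The heart $\cB_0$ in the proof of Proposition~\ref{prop:glue} is semisimple, and the realization functor $\Db(\cB_0)\rightarrow\cD_0$ is not an equivalence. Nevertheless, by Theorem~\ref{thm:A} the class of degree two is a Yoneda extension in $\cB$. Any exact sequence representing it must pass through objects outside $\cB_0$.
\end{exm}

\end{document}
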